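# Ritt's theorem for commuting transcendental meromorphic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two commuting transcendental meromorphic functions with at least one pole either have a common iterate or differ by a constant. We also prove that an entire function in the Eremenko–Lyubich class has a common iterate with every transcendental entire function that commutes with it.

## 1. Introduction

Write $f^n$ for the $n$-th iterate of $f$ and $J(f)$ for its Julia set. Two functions meromorphic in $\mathbb C$ *commute* if $f\circ g=g\circ f$ wherever both sides are defined. They have a *common iterate* if $f^m=g^n$ for some $m,n\ge1$.

Following work of Fatou and Julia, Ritt [Ri] proved in 1923 that commuting rational functions of degree at least two have a common iterate unless they come from power, Chebyshev or Lattès maps. Eremenko [Er] gave a dynamical proof. The corresponding problem for transcendental functions has remained open; see [Be05, Ts] and the survey [Ku].

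### Previous results

For functions with poles, Osborne and Sixsmith [OS] proved that only countably many meromorphic functions commute with a given transcendental $f$, and that the nonconstant rational ones are affine. They determined all the commuting functions in two examples. Tsantaris [Ts] proved that commuting functions with poles have the same Julia set unless they lie in the class $\mathcal P$ of functions with a single pole that is an omitted value. Ferreira [Fe] extended this to functions in $\mathcal P$ without simply connected fast escaping wandering domains. These results give no relation between the iterates of a general commuting pair.

For entire functions, Baker [Ba] proved countability. The commuting functions have been determined for various explicit families (see [Ku]), and by Ng [Ng] under generic primeness and ramification conditions. Bargmann [Bar, §4], as reported in [Be05], obtained a common iterate when $f$ and $g$ have a common repelling fixed point and their Julia set is not the whole plane.

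### New results

We settle the problem for all functions with a pole.

**Theorem A.** *Let $f$ and $g$ be commuting transcendental meromorphic functions, and suppose that $f$ has a pole. Then exactly one of the following holds.*

1. *$f^n=g^n$ for some $n\ge1$.*
2. *There is $c\ne0$ such that $g=f+c$ and $f(z+c)=f(z)+c$.*

**Corollary B.** *Let $f$ and $g$ be as in Theorem A.*

- (a) *If $f$ has finitely many poles, then $f^n=g^n$ for some $n\geq 1$.*
- (b) *If $f\in\mathcal P$, with a pole of order $m$ at $0$, then $g=\omega f$, where $\omega^{m+1}=1$ and $f(\omega z)=\omega f(z)$.*
- (c) *In all cases $J(f)=J(g)$.*

Part (c) removes the exception left in [Ts, Fe].

Alternative 2 occurs for $f(z)=z+\tan z$ and $c=\pi$. In alternative 1, $g$ need not be a Möbius function of $f$. For an example, put
$$E(t)=\frac{t\,e^{i\pi t/2}}{1-t},\qquad F=\frac12\Big(E+\frac1E\Big),\qquad f(z)=F(z^2),\qquad g(z)=F(1-z^2).$$
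Since $E(t)E(1-t)=i$, we have $f(z)^2+g(z)^2=1$. Hence $f\circ g=g\circ f$ and $f\circ f=g\circ g$. This example is modelled on the known entire pair $\cos(\pi z^2/2)$, $\sin(\pi z^2/2)$; compare [Ng].

Let $\mathcal B$ denote the Eremenko–Lyubich class of transcendental entire functions whose critical and finite asymptotic values form a bounded set.

**Theorem C.** *Let $f$ and $g$ be commuting transcendental entire functions without a common iterate, and let $p$ be a repelling fixed point of $f^r$. Then the points $g^k(p)$ are repelling fixed points of $f^r$, they tend to $\infty$, and they all have the same multiplier for large $k$.*

*Consequently, commuting transcendental entire functions $f$ and $g$ have a common iterate if $f\in\mathcal B$, or if they have a common periodic point that is repelling for $f$.*

This removes Bargmann's hypothesis on the Julia set. For $f\in\mathcal B$ it needs no hypothesis on fixed points or on $g$. We do not settle the problem for arbitrary entire functions.

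### Method

We start from the idea of [Fe] that a commuting map carries the structure of $f$ near $\infty$ to itself, with the shared poles allowing orbits to play "ping-pong" between a pole and $\infty$.

A shared pole produces a conformal germ $g\circ f^{-1}$ at $\infty$. This germ was used for one explicit function in [OS]. Its powers are defined on neighbourhoods of $\infty$ that may shrink. One round of ping-pong, built from the five islands theorem as in [Fe], replaces them by maps defined on a fixed neighbourhood (Lemma 3). If there is no common iterate, this forces the germ to be a translation.

Class $\mathcal P$ needs a separate rescaling argument. For Theorem C we make Ferreira's transport of outer sequences quantitative.

### Standard tools

Besides the theorems of Picard, Montel, Koebe and Koenigs, we use the following facts. In (T1) and (T2), $f$ is transcendental meromorphic.

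- **(T1)** [Be93] The set $J(f)$ is nonempty and perfect, and repelling periodic points are dense in it. If the backward orbit of $\infty$ is infinite, its closure is $J(f)$.
- **(T2)** (Ahlfors; [Be93, Lemma 5]) Among five discs with disjoint closures there is one, $D$, such that for every $R$ some domain in $\{|z|>R\}$ is mapped conformally onto $D$ by $f$.
- **(T3)** (Schottky) If $K$ is a compact subset of a domain $X$, there is $C$ such that every holomorphic $F:X\to\mathbb C\setminus\{0,1\}$ satisfies $\max_K\log^+|F|\le C(1+\min_K\log^+|F|)$.
- **(T4)** [EL] The class $\mathcal B$ is closed under iteration. If $F\in\mathcal B$, then $|zF'(z)/F(z)|\to\infty$ as $F(z)\to\infty$.

## 2. The germ defined by a pole

In Sections 2–4, $f$ and $g$ are as in Theorem A. A composition of copies of $f$ and $g$ is meromorphic outside a closed countable set. The complement of such a set in a domain is connected, so the identity theorem applies to these compositions.

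Put $P_0=\{\infty\}$ and $P_{j+1}=f^{-1}(P_j)\subset\mathbb C$. These sets are pairwise disjoint. For $j\geq1$, each point of $P_j$ is a pole of $f^j$, so it is isolated in $P_j$. The next observation is known [OS, Ts, Fe].

**Lemma 1.** *We have $g^{-1}(P_j)=P_{j+1}$ for all $j\ge0$.*

*Proof.* At a pole of exactly one of $f$ and $g$, exactly one of $f\circ g$ and $g\circ f$ would extend meromorphically. So $f$ and $g$ have the same poles, and the two compositions have the same domain. By induction,
$$g^{-1}(P_{j+1})=g^{-1}f^{-1}(P_j)=f^{-1}g^{-1}(P_j)=P_{j+2}.\qquad\square$$

We use the logarithmic coordinate near $\infty$. Let $H_R=\{\operatorname{Re}t>R\}$, and let *far right* mean on $H_R$ for some $R$. A *germ* is a map, defined far right, of the form
$$\gamma(t)=at+b+h(e^{-t/m}),$$
where $a>0$ is rational, $b\in\mathbb C$, $m\in\mathbb N$, and $h$ is holomorphic near $0$ with $h(0)=0$. Maps that agree far right are identified. Germs are the logarithms of convergent Puiseux series fixing $\infty$, and they form a group under composition. Write $T(t)=t+2\pi i$.

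We use two elementary facts.

- **(G1)** If $a=1$ and $\gamma(z)=z+b$ at points $z$ with arbitrarily large real part, then $h=0$.
- **(G2)** Suppose $F$ has a pole of order $m$ at $q$. Choose a local coordinate $\xi$ at $q$ in which $F=1/\xi^m$, and let $\chi(t)$ be the point with coordinate $e^{-t/m}$. Then $F\circ\chi=\exp$. If $F_1$ also has a pole at $q$, then $F_1\circ\chi=\exp\circ\gamma$ for a germ $\gamma$.

Apply (G2) to $f$ and $g$ at a common pole $p$. We obtain a germ $\varphi$ with
$$f\circ\chi=\exp,\qquad g\circ\chi=\exp\circ\varphi. \tag{1}$$
Since $f\circ g\circ\chi=g\circ f\circ\chi$, it satisfies
$$f\circ\exp\circ\varphi=g\circ\exp. \tag{2}$$

If every $P_j$ is finite, then Picard's theorem shows that $\bigcup_j P_j$ has at most two points, so $f\in\mathcal P$. We treat that case in Section 4.

## 3. Functions outside $\mathcal P$

Assume in this section that some $P_j$ is infinite and that $f^n\ne g^n$ for all $n\ge1$. We prove that $g-f$ is constant.

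Let $s\geq1$ be minimal with $P_s$ infinite. As the preimage of a finite set, $P_s$ is closed and discrete in $\mathbb C$. Hence $Z=\exp^{-1}(P_s)$ is closed, discrete and $T$-invariant, and it has points with arbitrarily large real part.

### 3.1. The group of symmetries

For $n\ge|k|$, put $W_{n,k}=f^{n+k}\circ g^{n-k}$. A germ $\gamma$ is a *symmetry of index $k\in\mathbb Z$* if the following hold on some half-plane $H_R$.

- **(S1)** For all $j\ge1$, we have $e^{\gamma(t)}\in P_j$ if and only if $e^t\in P_j$.
- **(S2)** For some $n\geq|k|$, we have $W_{n,k}\circ\exp\circ\gamma=W_{n,0}\circ\exp$.

The germ $T$ is a symmetry of index $0$. By Lemma 1, every germ satisfying (2) is a symmetry of index $1$.

**Lemma 2.** *The symmetries form a group $\mathcal G$, and the index is a well-defined homomorphism $\operatorname{ind}:\mathcal G\to\mathbb Z$. Every symmetry has the form $\gamma(t)=t+b(\gamma)+o(1)$, and $b:\mathcal G\to\mathbb C$ is a homomorphism.*

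*Proof.* Composing (S2) on the left with maps $W_{n',l}$ gives
$$W_{n,k+l}\circ\exp\circ\gamma=W_{n,l}\circ\exp$$
for every $l$ and all large $n$. So indices add under composition and change sign under inversion.

If $\gamma$ had two indices $k>l$, then $W_{n,k}=W_{n,l}$ for large $n$. Cancelling the common right factor $f^{n+l}\circ g^{n-k}$ would give $f^{k-l}=g^{k-l}$, contrary to our assumption.

Suppose that a symmetry $\gamma$ has leading coefficient $a\neq1$. After inverting it, we may assume $a>1$. Far right we then have $\operatorname{Re}\gamma(t)\ge\operatorname{Re}t$ and $|(\gamma^{-1})'|\le\rho<1$ for a constant $\rho$. Fix $z\in Z$ sufficiently far right. Pull back the point $\gamma^n(z)+2\pi i\in Z$ along the orbit of $z$. This gives a point of $Z\setminus\{z\}$ within $2\pi\rho^n$ of $z$, for every $n$, which contradicts discreteness. So $a=1$, and additivity of $b$ follows. $\square$

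**Lemma 3 (ping-pong).** *There is $R_0$ with the following property. For each $k\in\mathbb Z$ there is a symmetry $\gamma_k$ of index $k$ such that $\exp\circ\gamma_k$ extends to a holomorphic function $\Gamma_k:H_{R_0}\to\mathbb C$, and*
$$\Gamma_k(t)\in P_j\iff e^t\in P_j\qquad(t\in H_{R_0},\ j\ge1). \tag{3}$$

*Proof.* Apply (T2) to five discs centred at points of $P_s$. Let $D$ be the resulting disc and $q$ its centre. Since $f^s$ has a pole at $q$, (G2) gives $R_0$ and a map $\chi_q:H_{R_0}\to D$ with $f^s\circ\chi_q=\exp$. These choices do not depend on $k$.

Given $k$, choose $R$ such that $\varphi^k$ is defined and satisfies (S1) and (S2) on $H_R$. By (T2), there is a holomorphic map $\iota:D\to H_R$ with $f\circ\exp\circ\iota=\mathrm{id}$. Put $\tau=\iota\circ\chi_q$, so that $f^{s+1}\circ\exp\circ\tau=\exp$. Define
$$\Gamma_k=f^{s+1}\circ\exp\circ\varphi^k\circ\tau .$$

For $t\in H_{R_0}$, the point $e^{\tau(t)}$ is not in $P_1\cup\dots\cup P_{s+1}$. By (S1), neither is $\exp\varphi^k(\tau(t))$. Hence $\Gamma_k$ is holomorphic on $H_{R_0}$. Applying (S1) to $P_{j+s+1}$ gives (3).

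Since $e^{\iota(q)}\in P_{s+1}$, (S1) also shows that $f^{s+1}\circ\exp\circ\varphi^k\circ\iota$ has a pole at $q$. By (G2), $\Gamma_k=\exp\circ\gamma_k$ far right, for some germ $\gamma_k$. Finally, $f^{s+1}$ commutes with $W_{n,k}$ and $W_{n,0}$. So for large $n$,
$$W_{n,k}\circ\Gamma_k=f^{s+1}\circ W_{n,0}\circ\exp\circ\tau=W_{n,0}\circ\exp.\qquad\square$$

### 3.2. No symmetry is attracting or repelling

**Lemma 4.** *We have $\operatorname{Re}b(\gamma)=0$ for all $\gamma\in\mathcal G$.*

*Proof.* Suppose that $\eta\in\mathcal G$ and that $\beta=b(\eta)$ has positive real part.

*Step 1: linearising the group.* Apply Koenigs' theorem in a variable $e^{-t/m}$ in which $\eta$ is holomorphic. It gives a germ $B(t)=t+o(1)$ that commutes with $T^m$ and satisfies $B\eta B^{-1}(t)=t+\beta$. Far right, $B(Z)$ is discrete and has periods $\beta$ and $2\pi im$. It therefore agrees there with a set $Z_*$ that is a nonempty finite union of cosets of the lattice $\beta\mathbb Z+2\pi im\mathbb Z$.

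Let $\gamma\in\mathcal G$. For $z\in Z_*$ far right, the number $B\gamma B^{-1}(z)-z$ lies in the closed discrete set $Z_*-Z_*$. It tends to $b(\gamma)$ as $\operatorname{Re}z\to\infty$, so it eventually equals $b(\gamma)$. By (G1),
$$B\gamma B^{-1}(t)=t+b(\gamma).$$

Thus $b$ maps $\mathcal G$ isomorphically onto a lattice that contains $2\pi i$ and preserves $Z_*$. The index is a nonzero homomorphism on this lattice and vanishes at $2\pi i$. So there is a real number $\kappa\neq0$ with
$$\operatorname{ind}\gamma=\kappa\operatorname{Re}b(\gamma)\qquad(\gamma\in\mathcal G). \tag{4}$$

*Step 2: extending the linearisation.* The function $\Theta=\exp\circ B^{-1}$ has period $2\pi i$, since $B$ commutes with $T$ by Step 1. Far right,
$$\Theta(t+b(\gamma_k))=\Gamma_k(B^{-1}(t)).$$
The right side is holomorphic on a half-plane that is independent of $k$, and $\operatorname{Re}b(\gamma_k)=k/\kappa$ is unbounded below. Hence $\Theta$ extends to an entire function. By (3) and (2),
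$$\Theta^{-1}(P_s)=Z_*,\qquad f(\Theta(t+b(\varphi)))=g(\Theta(t))\quad(t\in\mathbb C). \tag{5}$$
Write $\Theta(t)=\theta(e^t)$, with $\theta$ holomorphic in $\mathbb C^*=\mathbb C\setminus\{0\}$.

*Step 3: $\theta$ has a pole at $0$.* Fix $z\in Z$ far right. The points $\exp\eta^n(z)\in P_s$ tend to $\infty$, and their consecutive ratios tend to $e^\beta$. So there is $C_0$ such that for every $r\ge1$ we can find $u,v\in P_s$ with
$$r\le|u|\le C_0r,\qquad 2|u|\le|v|\le C_0|u|.$$

Choose a vertical line $\ell$ disjoint from $Z_*$, and let $m_n$ be the maximum of $|\Theta|$ on $\ell-n\beta$. Take $u,v$ as above with $r=1+m_n$. The function
$$\frac{\Theta(t-n\beta)-u}{v-u}$$
omits $0$ and $1$ on the domain $\mathbb C\setminus Z_*$, and has modulus at most $2$ on $\ell$. By (T3) and periodicity, it is bounded on $\ell-\beta$ independently of $n$. Thus $m_{n+1}\le C(1+m_n)$, so $m_n$ grows at most geometrically. Cauchy's estimates for the Laurent coefficients now show that $\theta$ is meromorphic at $0$.

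The set $\theta^{-1}(P_s)$ accumulates at $0$, while $P_s$ is closed and discrete and $\theta$ is nonconstant. So $\theta$ is not holomorphic at $0$. It has a pole there, say of order $d\ge1$.

*Step 4: the contradiction.* Far right, $\Theta(-t)=\exp\mu(t)$ for a germ $\mu$ with leading coefficient $d$. By (5), the germ
$$\tilde\varphi(t)=\mu\big(\mu^{-1}(t)-b(\varphi)\big)$$
satisfies (2). It is therefore a symmetry of index $1$. But $b(\tilde\varphi)=-d\,b(\varphi)$, so (4) gives $\operatorname{ind}\tilde\varphi=-d$. $\square$

### 3.3. The group is abelian

**Lemma 5.** *The group $\mathcal G$ is abelian.*

*Proof.* This is clear if $\mathcal G_0=\ker b$ is trivial, so assume that it is not. Each $\eta\in\mathcal G_0\setminus\{\mathrm{id}\}$ has an expansion
$$\eta(t)=t+\beta e^{-Nt}+\text{higher-order terms},$$
where $N=N(\eta)>0$ is rational and $\beta=\beta(\eta)\ne0$.

*Claim.* There are $\rho>0$ and points $z_n\in Z$ with $\operatorname{Re}z_n\to\infty$ such that
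$$\operatorname{dist}(z_n,Z\setminus\{z_n\})\ge\rho\,|e^{-Nz_n}|. \tag{6}$$

To prove this, put $u(t)=e^{Nt}/(N\beta)$ and take $z_0\in Z$ far right. Replacing $\eta$ by $\eta^{-1}$ changes the sign of $u$, so we may assume that $u_0=u(z_0)$ has nonnegative real part. Use $u$ as a coordinate on the sheet through $z_0$ over a sector $\{|u|>C,\ |\arg u|<3\pi/4\}$. There $\eta$ becomes a map $F$ with
$$F(u)=u+1+O(|u|^{-\delta}),\qquad F'(u)=1+O(|u|^{-1-\delta})$$
for some $\delta>0$. The constants do not depend on the sheet.

If $|u_0|$ is large, orbits starting in the disc $D(u_0,1)$ stay in the sector and satisfy $|F^n(u)|\ge(|u_0|+n)/2$. Multiplying derivatives along the orbit gives $|(F^n)'-1|\le1/2$ on this disc, for all $n$. Choose $r\le1$ such that $z_0$ is the only point of $Z$ with coordinate in $D(u_0,r)$. Then $F^n(D(u_0,r))$ contains $D(F^n(u_0),r/2)$. By (S1), $z_n=\eta^n(z_0)$ is the only point of $Z$ with coordinate in the latter disc. Since $dt/du=\beta e^{-Nt}$, the claim follows.

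Now let $\gamma\in\mathcal G_0\setminus\{\mathrm{id}\}$. By (G1), $\gamma(z_n)\in Z\setminus\{z_n\}$ for large $n$. So (6) gives $N(\gamma)\le N(\eta)$, and $|\beta(\gamma)|\ge\rho$ if equality holds. Exchanging the roles of $\gamma$ and $\eta$ shows that $N$ is the same for all nontrivial elements of $\mathcal G_0$. With $\beta(\mathrm{id})=0$, the map $\beta:\mathcal G_0\to\mathbb C$ is therefore an injective homomorphism with discrete image.

For $\gamma\in\mathcal G$ and $\eta\in\mathcal G_0$, direct substitution gives
$$\beta(\gamma\eta\gamma^{-1})=\omega(\gamma)\beta(\eta),\qquad \omega(\gamma)=e^{Nb(\gamma)}.$$
By Lemma 4, $|\omega(\gamma)|=1$. Multiplication by $\omega(\gamma)$ preserves a nontrivial discrete subgroup of $\mathbb C$, so $\omega(\gamma)$ is a root of unity. In particular $b(\varphi)\in2\pi i\mathbb Q$. Hence $\eta_0=\varphi^qT^l$ lies in $\mathcal G_0$ for some $q\ge1$ and $l\in\mathbb Z$. Its index is $q$.

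Suppose that some $\omega(\gamma)$ has order $r>1$. Then $\beta$ vanishes on $\prod_{j=0}^{r-1}\gamma^j\eta_0\gamma^{-j}$, so this product is the identity. This is impossible, because its index is $rq$.

Thus $\omega\equiv1$. It follows that $\mathcal G_0$ is central, and that $\mathcal G/\mathcal G_0\cong b(\mathcal G)\subset(2\pi i/N)\mathbb Z$ is cyclic. Hence $\mathcal G$ is abelian. $\square$

### 3.4. The germ is a translation

The next lemma is in the spirit of Levin's theorem on symmetries of rational Julia sets [Le] and of the countability proofs in [Ba, BH, OS].

**Lemma 6.** *Let $U$ be a connected neighbourhood of a repelling periodic point of $f$. Suppose that holomorphic maps $h_n:U\to\mathbb C$ converge uniformly to the identity and satisfy $h_n(U\cap P_j)\subset P_j$ for all $j$. Then $h_n=\mathrm{id}$ for large $n$.*

*Proof.* Let $r$ be the period and $\lambda$ the multiplier. Work in a linearising coordinate $x$, $|x|<1$, on a small neighbourhood of the periodic point. By (T1), some $P_l$ contains a point $q$ with $0<|q|<1/2$. Choose $\delta\in(0,1/2)$ such that $D(q,\delta)\cap P_l=\{q\}$. Then $q_i=\lambda^{-i}q$ is the only point of $P_{l+ri}$ in $D(q_i,\delta|\lambda|^{-i})$.

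For large $n$ we have $|h_n(q)-q|<\delta$, and $|h_n'-1|<\delta/|\lambda|$ on $|x|\le1/2$. The first inequality gives $h_n(q_0)=q_0$. If $h_n(q_i)=q_i$, the second gives
$$|h_n(q_{i+1})-q_{i+1}|\le\frac{\delta}{|\lambda|}|q_{i+1}-q_i|<\delta|\lambda|^{-i-1},$$
so $h_n(q_{i+1})=q_{i+1}$. Thus $h_n$ fixes every $q_i$, and the identity theorem applies. $\square$

By Lemma 5, every symmetry commutes with $T$. It therefore descends, under $w=e^t$, to a conformal map near $\infty$. These maps commute with each other. Symmetries of different index give different maps, since $\operatorname{ind}T=0$. Denote the maps induced by $\varphi$ and $\gamma_k$ by
$$\sigma(w)=cw+d+O(1/w),\qquad \psi_k(w)=c_kw+d_k+O(1/w).$$
We know the following.

- By Lemma 4, $|c|=|c_k|=1$.
- The map $\sigma$ has infinite order, and the $\psi_k$ are pairwise distinct.
- By Lemma 3, every $\psi_k$ is holomorphic on $Y=\{e^{R_0}<|w|<\infty\}$, and $\psi_k^{-1}(P_j)=Y\cap P_j$ for all $j\geq1$.

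Comparing constant terms in $\sigma\circ\psi_k=\psi_k\circ\sigma$ gives
$$(c-1)d_k=(c_k-1)d. \tag{7}$$
Fix a circle $S=\{|w|=R\}\subset Y\setminus P_s$, and let $k\to+\infty$.

*Step 1: $\max_S|\psi_k|\to\infty$.* Otherwise, by the maximum principle, a subsequence of the functions $\psi_k(w)-c_kw$ is uniformly bounded on $|w|\geq R$. A further subsequence $\psi_{k_i}$ then converges locally uniformly on $|w|>R$ to a map $c'w+O(1)$ with $|c'|=1$. This limit is univalent near $\infty$.

Since $J(f)$ is unbounded, (T1) provides a repelling periodic point near which the limit is univalent. On a fixed neighbourhood of that point, the maps $\psi_{k_i}^{-1}\circ\psi_{k_{i+1}}$, formed with local inverses, tend to the identity and preserve every $P_j$. By Lemma 6, $\psi_{k_i}=\psi_{k_{i+1}}$ for large $i$. This is a contradiction.

*Step 2: the oscillation of $\psi_k$ on $S$.* Choose $q\in Y\cap P_s$ and a closed disc $\Delta\subset Y$ about $q$ with $\Delta\cap P_s=\{q\}$. Put $p_k=\psi_k(q)\in P_s$. Let $p_k'$ be a nearest point to $p_k$ in $P_s\setminus\{p_k\}$, and put $\delta_k=|p_k'-p_k|$.

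The function $(\psi_k-p_k)/(p_k'-p_k)$ omits $0$ and $1$ on $Y\setminus P_s$. It vanishes at $q$ and omits $1$ on $\Delta$. By Rouché's theorem, its minimum modulus on $\partial\Delta$ is at most $1$. So (T3) gives a constant $A$, independent of $k$, with
$$|\psi_k-p_k|\le A\delta_k\quad\text{on }S. \tag{8}$$
Since $d_k$ is the mean of $\psi_k$ over $S$, we also have $|d_k-p_k|\le A\delta_k$.

If $p_k$ were bounded along a subsequence, then so would $\delta_k$ be, and (8) would contradict Step 1. Hence $p_k\to\infty$.

*Step 3: $c=1$.* For each $l\ge1$, the map $\sigma^l$ preserves $P_s$ near $\infty$ and has no fixed points in a punctured neighbourhood of $\infty$. So $\delta_k\le|\sigma^l(p_k)-p_k|$ for large $k$. Consequently
$$\limsup_{k\to\infty}\frac{\delta_k}{|p_k|}\le\inf_{l\ge1}|c^l-1|=0.$$
It follows that $d_k\to\infty$. Now (7) gives $c=1$, and then $c_kd=d$.

*Step 4: $\sigma(w)=w+d$.* Since $c=1$, we have $\delta_k\le|\sigma(p_k)-p_k|=|d|+o(1)$. By (8), the functions $\psi_k(w)-c_kw-d_k$ are uniformly bounded on $S$. They vanish at $\infty$, so there is $A'$, independent of $k\geq1$, with
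$$|\psi_k(w)-c_kw-d_k|\le A'/|w|\qquad(|w|\ge R). \tag{9}$$

For a sufficiently large $R'$, independent of $k$, both $\sigma\circ\psi_k$ and $\psi_k\circ\sigma$ are therefore holomorphic on
$$\{w:\ |w|>R',\ |c_kw+d_k|>R'\}.$$
This set is the complement of the union of two closed discs, so it is connected. The two compositions agree near $\infty$, and hence throughout the set.

Fix $x$ with $|x|>R'$, and put $w_k=(x-d_k)/c_k$. Then $w_k\to\infty$. By (9),
$$\psi_k(w_k)\to x,\qquad \psi_k(\sigma(w_k))=x+c_kd+o(1)\to x+d.$$
Hence $\sigma(x)=x+d$.

Since $\sigma$ has infinite order, $d\ne0$. By (1), $g=\sigma\circ f=f+d$ near the pole $p$, and hence everywhere. Commutation now reads $f(f(z)+d)=f(f(z))+d$, so $f(z+d)=f(z)+d$. This is alternative 2 of Theorem A.

## 4. Functions in $\mathcal P$

Conjugate by a translation so that the pole is at $0$. By Lemma 1,
$$f(z)=z^{-m}e^{u(z)},\qquad g(z)=z^{-n}e^{v(z)},$$
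where $m,n\ge1$ and $u,v$ are nonconstant entire functions. We prove Corollary B(b).

Let $M(r,\cdot)$ denote the maximum modulus on $|z|=r$. For large $r$, $M(r,f)$ is strictly increasing and equals the maximum of $|f|$ on $1/r\le|z|\le r$. The same holds for $g$. By (2), there is $A\geq1$ such that for large $r$,
$$M(r,f)\le M(r^A,g),\qquad M(r,g)\le M(r^A,f). \tag{10}$$

*Step 1: a joint rescaling of Wiman–Valiron type.* The function
$$L(x)=\log\max\{M(e^x,u),M(e^x,v)\}$$
is convex and strictly increasing, and $L(x)\ge x-O(1)$ as $x\to\infty$. Let $a(x)>0$ be its right derivative.

For each $j\geq1$ there is $y_j\ge j$ with
$$a\big(y_j+2j/a(y_j)\big)\le(1+j^{-2})\,a(y_j).$$
Otherwise, iterating $y\mapsto y+2j/a(y)$ from $y=j$ would give a convergent sequence along which $a$ grows geometrically, which is impossible.

Put $a_j=a(y_j)$, $x_j=y_j+j/a_j$ and $R_j=e^{L(x_j)}$. Then
$$L(x_j+\xi/a_j)\le L(x_j)+\xi+1/j\qquad(-j\le\xi\le j).$$
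Choose $t_j$ with $\operatorname{Re}t_j=x_j$ and $|\operatorname{Im}t_j|\le\pi$ such that $\max(|u|,|v|)=R_j$ at $e^{t_j}$. Set $z_j(w)=\exp(t_j+w/a_j)$.

Along a subsequence, $(u\circ z_j)/R_j$ and $(v\circ z_j)/R_j$ converge locally uniformly to entire functions bounded in modulus by $|e^w|$. By Liouville's theorem the limits are $\alpha e^w$ and $\beta e^w$, where $\max(|\alpha|,|\beta|)=1$. Since $(t_j+w/a_j)/R_j\to0$, there are entire functions $F_j,G_j$ with
$$f\circ z_j=e^{F_j},\qquad g\circ z_j=e^{G_j},\qquad F_j/R_j\to\alpha e^w,\qquad G_j/R_j\to\beta e^w .$$

*Step 2: $\alpha\beta\ne0$.* Suppose that $\beta=0$. Let $\Delta$ be a closed unit disc centred at a point where $\alpha e^w=1$. For large $j$, Rouché's theorem shows that $F_j(\Delta)$ contains the segment $[R_j,R_j+2\pi i]$. So $f(z_j(\Delta))$ contains the circle of radius $e^{R_j}$ about $0$. Also $|G_j|\le R_j/(2A)$ on $\Delta$. Commutation and (10) give
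$$M(e^{R_j},g)\le M(e^{R_j/(2A)},f)\le M(e^{R_j/2},g),$$
a contradiction. By symmetry, $\alpha\ne0$.

*Step 3: a second rescaling.* Put $\kappa=\beta/\alpha$, and choose $w_*$ with $\alpha e^{w_*}=i$. By Hurwitz's theorem there are $w_j\to w_*$ with $F_j(w_j)=iR_j$. Put $Z_j(\zeta)=z_j(w_j+\zeta/(iR_j))$. Convergence of $F_j'/R_j$ and $G_j'/R_j$ gives, locally uniformly in $\zeta$,
$$f(Z_j(\zeta))=e^{iR_j}e^{\zeta+o(1)},\qquad g(Z_j(\zeta))=b_je^{\kappa\zeta+o(1)},$$
where $b_j=g(Z_j(0))$.

By the first formula, the functions $f\circ g\circ Z_j=g\circ f\circ Z_j$ are locally uniformly bounded. By the second, the image of a fixed large disc under $g\circ Z_j$ contains the circle of radius $|b_j|$ about $0$, for large $j$. Hence $M(|b_j|,f)$ is bounded, and $b_j$ stays in a compact subset of $\mathbb C^*$.

Pass to a subsequence with $e^{iR_j}\to x_*$ and $b_j\to y_*\neq0$. Then
$$f(y_*e^{\kappa\zeta})=g(x_*e^\zeta)\qquad(\zeta\in\mathbb C). \tag{11}$$

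*Step 4: conclusion.* After translating $\zeta$ and adjusting $x_*,y_*$, we may assume that $f'(y_*)\ne0$. Near $(x_*,y_*)$, the equation $f(y)=g(x)$ then determines $y$ uniquely as a function of $x$. By (11), this function is $y=y_*(x/x_*)^\kappa$.

For large $j$ and small $\zeta$, the point $(f(Z_j(\zeta)),g(Z_j(\zeta)))$ is near $(x_*,y_*)$ and solves the same equation. Thus $g'/g=\kappa f'/f$ on an open set, and hence everywhere. Comparing residues at $0$ gives $\kappa=n/m$. So $|g|=C|f|^\kappa$ for a constant $C>0$.

Let $h(x)=\log M(e^x,f)$, a convex function. Equation (11) gives $h(\kappa x+C_1)=\kappa h(x)+C_2$ for some constants $C_1,C_2$. So the right derivative of $h$ is invariant under $x\mapsto\kappa x+C_1$. If $\kappa\ne1$, iterating this map or its inverse moves every $x$ into one fixed compact interval. The derivative of $h$ would then be bounded, which is impossible because $f$ is transcendental.

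Hence $\kappa=1$ and $g=\omega f$ for a constant $\omega$. Commutation gives $f(\omega z)=\omega f(z)$. Comparing leading Laurent coefficients at $0$ gives $\omega^{m+1}=1$. This proves Corollary B(b). It also gives $g^{m+1}=\omega^{m+1}f^{m+1}=f^{m+1}$.

**End of the proofs of Theorem A and Corollary B.** Sections 3 and 4 show that one of the two alternatives holds. In alternative 2 we have $g^n=f^n+nc$, so the alternatives are exclusive. Alternative 2 also makes the set of poles invariant under translation by $c$, which gives part (a). Part (c) follows from the common iterate when $f\in\mathcal P$, and from Lemma 1 and (T1) otherwise. $\square$

## 5. Entire functions: proof of Theorem C

We combine the Poincaré function method of Fatou, Julia and Eremenko [Er] with a function that measures the rate of escape. This function is built from filled images of discs, as in the description of the fast escaping set in [RS]. We track it under the commuting map, as in [BH, Fe].

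Replace $f$ by $f^r$, and let $\lambda=f'(p)$. Let $\Phi$ be the Poincaré function at $p$. It is the entire function with
$$\Phi(0)=p,\qquad\Phi'(0)=1,\qquad\Phi(\lambda t)=f(\Phi(t)),$$
and it is transcendental.

Put $p_k=g^k(p)$, and let $d_k$ be the local degree of $g^k$ at $p$. Then $d_k$ divides $d_{k+1}$. From $f(g^k(\Phi(t)))=g^k(\Phi(\lambda t))$ we see that $p_k$ is a fixed point of $f$ with multiplier $\lambda^{d_k}$.

Let $\Phi_k$ be the Poincaré function at $p_k$. Near $0$, the function $h=\Phi_k^{-1}\circ g^k\circ\Phi$ satisfies $h(\lambda t)=\lambda^{d_k}h(t)$, so it is a monomial. Thus
$$g^k(\Phi(t))=\Phi_k(a_kt^{d_k}),\qquad a_k\ne0. \tag{12}$$

### 5.1. The rate of escape

For a bounded domain $X$, let $\widehat X$ be the union of $X$ and its bounded complementary components. This is a simply connected domain. For a nonconstant entire function $F$, the maximum principle gives $F(\widehat X)\subset\widehat{F(X)}$.

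Put $W=f\circ g$. Let $\Omega_n(r)$ be the set $\widehat X$ for $X=W^n(\Phi(D(0,r)))$. These sets increase with $r$, and $W(\Omega_n(r))\subset\Omega_{n+1}(r)$. Define
$$V(x)=\inf\{r>0:\ W^n(x)\in\Omega_n(r)\text{ for some }n\geq0\},\qquad U=V\circ\Phi .$$
If the condition holds for one $n$, it holds for all larger $n$. So $V(x)=V(y)$ whenever $W^n(x)=W^n(y)$ for some $n$. Since the sets $\Omega_n(r)$ are open, $V$ is upper semicontinuous.

**Lemma 7.** *We have $U(t)\le|t|$, with equality at some point of every circle $|t|=r>0$. The function $U$ is invariant under only finitely many rotations about $0$.*

*Proof.* The inequality follows by taking $n=0$. The sets $\{t:|t|=r,\ W^n(\Phi(t))\notin\Omega_n(r)\}$ are compact and decrease with $n$. Each contains a point of maximum modulus of $W^n\circ\Phi$, so each is nonempty. At a point of their intersection, $U(t)=r$.

Suppose that $U$ is invariant under infinitely many rotations. These form a dense subgroup of the circle, so upper semicontinuity gives $U(t)=|t|$ everywhere. Then $\Phi(t)$ determines $|t|$, which contradicts Picard's theorem. $\square$

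By (12), $W^k\circ\Phi$ is invariant under rotation through $2\pi/d_k$, and hence so is $U$. Lemma 7 shows that $d_k$ is eventually constant. This proves the assertion about multipliers.

### 5.2. The points $p_k$ tend to $\infty$

Suppose that they do not. The fixed points of $f$ form a closed discrete set, so some $p_k$ is periodic under $g$. Replace $p$ by this point and $g$ by an iterate, and conjugate by a translation. We may then assume that $p=0=g(0)$. Define $\Phi$, $V$ and $U$ for these new data.

Now $\lambda^{d_1}=\lambda$, so $d_1=1$, and (12) reads $g(\Phi(t))=\Phi(\mu t)$ for some $\mu\neq0$. We have $|\mu|>1$. Otherwise the iterates of $g$ would be normal on $\Phi(\mathbb C)$, which omits at most one point of $\mathbb C$.

Write $\Omega(r)=\Omega_0(r)$ and $m(r)=M(r,\Phi)$. Then $\Omega_n(r)=\Omega(|\lambda\mu|^nr)$, and
$$f(\Omega(r))\subset\Omega(|\lambda|r),\qquad g(\Omega(r))\subset\Omega(|\mu|r). \tag{13}$$
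On $D(0,r)$, the function $\Phi$ is subordinate to a Riemann map onto $\Omega(r)$. Koebe's growth and one-quarter theorems therefore give
$$D\big(0,m(r/2)/8\big)\subset\Omega(r)\subset D(0,m(r)). \tag{14}$$
In particular, $V$ is finite.

By (13) and (14), $m(2|\lambda|r)\ge M(m(r)/8,f)$. Since $f$ is transcendental, $\log m(2|\lambda|r)/\log m(r)\to\infty$. So **$\Phi$ has infinite order**. We now obtain a contradiction to this.

*Step 1: $U$ is homogeneous along spirals.* By (13) and commutation, $V\circ f\le|\lambda|V$ and $V\circ g\le|\mu|V$. The definition of $V$ gives $V\circ W=|\lambda\mu|V$. So both inequalities are equalities. In particular, $V$ vanishes at the periodic points of $f$.

It follows that $U(st)=|s|U(t)$ for all $s$ in the group generated by $\lambda$ and $\mu$. For $s$ in the closure of this group in $\mathbb C^*$, semicontinuity gives $U(st)\ge|s|U(t)$. Applying this also to $1/s$ gives equality.

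Since there is no common iterate, $\lambda$ and $\mu$ are multiplicatively independent. So $\log\lambda$, $\log\mu$ and $2\pi i$ generate a subgroup of $\mathbb C$ of rank three. Such a subgroup is not discrete, so its closure contains a line $\mathbb R\zeta$. By Lemma 7, $\operatorname{Re}\zeta\ne0$, and we normalise $\operatorname{Re}\zeta=1$. Thus
$$U(e^{\tau\zeta}t)=e^\tau U(t)\qquad(\tau\in\mathbb R). \tag{15}$$

*Step 2: $V$ is constant along another family of curves.* By (T1), $f$ has a repelling periodic point $\Phi(t_1)$ with $t_1\ne0$ small and $\Phi'(t_1)\ne0$. Let $l$ be its period and $\nu$ its multiplier. Let $\Psi$ be a Poincaré function of $f^l$ at this point, scaled so that near $0$,
$$\Psi(t)=\Phi(t_1e^{h(t)}),\qquad h(t)=t+O(t^2).$$

Put $\tilde U=V\circ\Psi$. Then $\tilde U(\nu t)=|\lambda|^l\tilde U(t)$. By (15), $\tilde U(h^{-1}(h(t)+\tau\zeta))=e^\tau\tilde U(t)$ for small $t$ and $\tau$.

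Fix $t\in\mathbb C$ and $\tau\in\mathbb R$, and let $n\to\infty$ along a sequence with $(\nu/|\nu|)^n\to1$. The points
$$\nu^n\,h^{-1}\big(h(\nu^{-n}t)+|\nu|^{-n}\tau\zeta\big)$$
tend to $t+\tau\zeta$. At these points $\tilde U$ takes the values $\exp(|\nu|^{-n}\tau)\,\tilde U(t)$. By semicontinuity, $\tilde U(t+\tau\zeta)\ge\tilde U(t)$. Since $t$ and $\tau$ are arbitrary, $\tilde U$ is constant on every line parallel to $\zeta$.

*Step 3: $V$ is positive on an open set.* Choose $t_0$ with $U(t_0)>0$. By (15), $V$ is positive and strictly increasing along the curve $\tau\mapsto\Phi(e^{\tau\zeta}t_0)$. All but countably many complex numbers are values of $\Psi$ at noncritical points. So a subarc of this curve lifts under $\Psi$.

By Step 2, the lifted arc meets each line parallel to $\zeta$ at most once. The lines that it meets therefore cover an open strip, on which $\tilde U>0$. Hence $V$, and so also $U$, is positive on a nonempty open set.

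*Step 4: the contradiction.* By Step 3 and (15), $U\circ\exp$ is positive on a strip
$$\{x_0+\zeta(\tau+iy):\ \tau\in\mathbb R,\ |y|<\varepsilon\}.$$
On this strip, $\Phi\circ\exp$ omits all periodic points of $f$. Put $x(\tau)=\Phi(e^{x_0+\tau\zeta})$. Applying (T3) to successive segments of the centre line gives $\log|x(\tau)|\le e^{C\tau}$ for large $\tau$.

On the other hand, $V(x(\tau))=ce^\tau$ with $c>0$, so $x(\tau)\notin\Omega(ce^\tau/2)$. By (14), $|x(\tau)|\ge m(ce^\tau/4)/8$. The two estimates show that $\Phi$ has finite order. This contradiction proves that $p_k\to\infty$.

### 5.3. The two consequences

Suppose that $f$ and $g$ have no common iterate. A point that is periodic under $g$ does not tend to $\infty$ under iteration of $g$. So no repelling periodic point of $f$ is periodic under $g$.

By (T1), $f$ has a repelling periodic point. What we have proved shows that some $f^r$ has a sequence of fixed points tending to $\infty$, all with the same multiplier. By (T4), $f\notin\mathcal B$. This completes the proof of Theorem C. $\square$
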